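\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ppn}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Minimum-weight cycle factors and multi-index assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lightest partition of the vertices into cycles of length $d$ in the stochastic mean-field distance model, together with the random $d$-dimensional axial assignment problem. For $d\ge3$ both problems are NP-hard, and the growth of the optimum was known only up to constant factors. We prove that for every $d$ the rescaled optimum converges to a constant. The same holds for $H$-factors with $H$ strictly $1$-balanced, and for perfect matchings in complete uniform hypergraphs. We also show that the constant predicted by Martin, M\'ezard and Rivoire is a lower bound for the limit. The proof combines an interpolation for covers with an elementary estimate on the cost of removing one vertex. This estimate also gives a short new proof of the order of magnitude.
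\end{abstract}

\maketitle

\section{Introduction}

Given a fixed graph or digraph $H$ on $d$ vertices, an \emph{$H$-factor} of a weighted network is a collection of disjoint copies of $H$ covering all the vertices. The basic example is a partition into cycles of length $d$; problems of this type arise in the clearing of barter exchanges \cite{ABS}. A close relative is the \emph{$d$-dimensional axial assignment problem} \cite{Pie}, which asks for $n$ entries of an $n\times\cdots\times n$ array, no two agreeing in any of the $d$ indices, with the smallest sum. For $d=2$ these are matching problems. For $d\ge3$ they are NP-hard \cite{Kar,KH}.

The standard setting for the typical behavior of such problems is the stochastic mean-field distance model, in which the weights are independent unit-rate exponentials. Limiting constants are known in this model for the minimum spanning tree \cite{Fri}, the assignment problem \cite{Ald92,Ald01} and the traveling salesman problem \cite{Was}. For the assignment problem there is also a central limit theorem \cite{Mor}. The single cycle of minimum mean weight was analyzed by Mathieu and Wilson \cite{MW} and by Ding, Sun and Wilson \cite{DSW}, and long light paths in \cite{Din,AH}. In each case the leading constant can be read off from the tree that describes the network locally.

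Much less is known when all vertices must be covered by light cycles of a fixed length, or by hyperedges. Even the order $n^{2-d}$ of the axial assignment problem was open for $d\geq 3$ (see \cite{FS}) until Frankston, Kahn, Narayanan and Park \cite{FKNP} deduced it from their theorem on fractional expectation thresholds. Federico and Larsson \cite{FL} found the order of the minimum-weight $H$-factor, and proved concentration, when $H$ contains a cycle. Martin, M\'ezard and Rivoire \cite{MMR04,MMR05} used the cavity method to predict that the rescaled multi-index optimum converges. They found a frozen glassy phase at low temperature, where the replica symmetric description that solves the case $d=2$ breaks down. To our knowledge, convergence has not been proved for these problems in general, nor for three-dimensional assignments or triangle factors in particular. We prove it here.

\subsection{Main result}

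A graph or digraph $H$ with $d\ge2$ vertices and $\kappa\ge1$ edges is \emph{strictly $1$-balanced} if $e(J)/(v(J)-1)<\kappa/(d-1)$ for every proper subgraph $J$ with at least two vertices. Examples are cycles, directed cycles and cliques.

\begin{theorem}\label{t:main}
Let $d\ge2$, and let all weights be independent unit-rate exponentials. The following limits hold in $L^1$ as $n\to\infty$, through multiples of $d$ in \textup{(a)} and \textup{(c)}. The constants $\gamma_{d,\kappa}$ and $\gamma_d^\times$ are finite and positive, and depend only on their subscripts.
\begin{enumerate}[\rm(a)]
\item If $H$ is strictly $1$-balanced with $d$ vertices and $\kappa$ edges, then the minimum weight $Z$ of an $H$-factor of the complete graph or digraph on $n$ vertices satisfies
\[
\frac{Z}{n^{1-(d-1)/\kappa}}\longrightarrow
\frac{\gamma_{d,\kappa}}{d}\Big(\frac{\kappa!\,|\Aut H|}{d}\Big)^{1/\kappa}.
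\]
\item The optimum $Z$ of the $d$-dimensional axial assignment problem satisfies $n^{d-2}Z\to\gamma^\times_d$.
\item The minimum weight $Z$ of a perfect matching of the complete $d$-uniform hypergraph on $n$ vertices satisfies $n^{d-2}Z\to(d-1)!\,\gamma_{d,1}/d$.
\end{enumerate}
Moreover $\gamma_{d,1}\le\gamma_d^\times$.
\end{theorem}

For example, the best partition of the complete digraph into $d$-cycles has mean edge weight asymptotic to $\gamma_{d,d}\,(d!)^{1/d}d^{-1}n^{-1+1/d}$. This should be compared with the value $1/(ne)$ for a single long cycle \cite{MW,DSW}. Our second result bounds the constants from below.

\begin{theorem}\label{t:cavity}
Let $\beta>0$, and let $S$ be the sum of the points of a Poisson process on $(0,\infty)$ with intensity $\pi$. Suppose that $\E|\log S|^{\kappa+1}<\infty$, and let $S_1,\dots,S_d$ be independent copies of $S$. Then
\begin{equation}\label{e:cavity}
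\begin{aligned}
\beta\gamma_{d,\kappa}\ge{}& d\int\E\log\Big(1+\frac rS\Big)\pi(dr)-d\,\E\log S\\
&-\int_0^\infty\E\log\Big(1+\frac{e^{-\beta t}}{S_1\cdots S_d}\Big)\kappa t^{\kappa-1}\,dt .
\end{aligned}
\end{equation}
\end{theorem}

Suppose that $\pi$ is the intensity of the points $e^{-\beta\xi_i}/(S_{i,1}\cdots S_{i,d-1})$, where $(\xi_i)$ is a Poisson process of intensity $\kappa t^{\kappa-1}dt$ and the $S_{i,j}$ are independent copies of $S$. This is the cavity equation of \cite{MMR04,MMR05}, and the right side of \eqref{e:cavity} is then $\beta$ times the replica symmetric free energy. The prediction of those papers is that, for $\kappa=1$ and $d\geq3$, the limit equals this free energy at the value of $\beta$ where the entropy vanishes. Theorem~\ref{t:cavity} gives one of the two inequalities. We do not prove the other, so the numerical value of the limit for $d\ge3$ remains conjectural.

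\subsection{Proof ideas}

The usual way to prove that a limit exists without computing it is the interpolation method \cite{GT,FLe,PT,BGT}. It requires a convexity property, which is not available when hyperedges are added one at a time to a matching problem. We therefore change the problem. A family of $m$ sets of size $d$ that covers $dm$ vertices is automatically a partition, so disjointness can be replaced by a bound on the number of sets and a penalty for each uncovered vertex. If the \emph{vertices} are now added one at a time, the required convexity is that of the exponential function. The bookkeeping is close to that of interpolations with prescribed degrees \cite{Mon,Sal}.

This gives a limit for solutions that leave a small fraction $\ep$ of the vertices uncovered. The main obstacle is to cover the rest. In the axial problem, matching $\ep n$ given vertices of each class among themselves costs about $\ep^{2-d}$ times the whole optimum. A direct patching argument is thus of no use for $d\ge3$.

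We never complete a partial solution. Instead we fix the number of sets, and shrink the vertex set one vertex at a time until there is no room to spare. Suppose there are $k$ surplus vertices, and that deleting the vertex $y$ raises the optimum by much more than the weight of the set covering $y$. Then that set has an unusually high threshold for entering the solution. Replacing $y$ by any of the $k$ uncovered vertices gives $k$ other sets with thresholds at least as high. However, a set with a high threshold has a good chance of being used at a high weight, so the total weight of the optimum limits the number of such sets. The resulting bound on the relative cost of deleting $y$ is $O(n^{-\sigma}k^{\sigma-1})$ for some $\sigma>0$, and its sum over $k\le\ep n$ is $O(\ep^\sigma)$.

Comparing vertex sets that differ in a single vertex is an idea from the work of Johansson, Kahn and Vu on factors \cite{JKV}. The relation between thresholds and the expected optimum is familiar from the case $d=2$ \cite{Ald01,Was}. Our proof does not use the results of \cite{JKV,FKNP,FL}.

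\section{Preliminaries}\label{s:prelim}

\subsection*{Notation}
The symbols $C$ and $\lesssim$ refer to constants that depend only on the model, that is, on $H$ or $d$. Other dependence is indicated. Asymptotic statements are for $m\to\infty$, where $m$ is defined next.

\subsection{Tiles and packings}
We treat the three models together. A \emph{tile} is a copy of $H$ in case (a), and a single hyperedge in cases (b) and (c), where we put $\kappa=1$. A tile $c$ thus has $\kappa$ edges and a set $V(c)$ of $d$ vertices. Its weight $w_c$ is the sum of its edge weights. A \emph{packing} is a set of vertex-disjoint tiles.

The vertices form $h$ classes, with $h=d$ in case (b) and $h=1$ otherwise. Each tile has $d/h$ vertices in each class. The \emph{instance of size $m$} has $n=dm/h$ vertices in each class, and $Z$ is the minimum weight of a packing of $m$ tiles.

The number of tiles is $(1+o(1))\rho m^d$, where $\rho$ equals $d^d/|\Aut H|$, $1$ and $d^d/d!$ in the three cases. From now on we divide all weights by
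\[
\omega=\omega_m=(\kappa!/\rho)^{1/\kappa}\,m^{-(d-1)/\kappa}.
\]
The edge weights then have density $\omega e^{-\omega t}$. Uniformly for bounded $t$, the sum over all tiles of the density of $w_c$ at $t$ is
\begin{equation}\label{e:density}
(1+o(1))\,m\,\kappa t^{\kappa-1}.
\end{equation}
In these units, Theorem~\ref{t:main} asserts that $Z/m$ converges to $\gamma_{d,\kappa}$ if $h=1$, and to $\gamma_d^\times$ if $h=d$.

We also consider the same model on larger \emph{ground sets} $U$, whose classes have between $n$ and $2n$ vertices, keeping the scale $\omega_m$. A class of size $n+k$ is said to have \emph{surplus} $k$.

\subsection{Overlapping tiles}
Strict balance is used only to show that light tiles rarely share edges. The argument is standard; compare \cite{Spe}.

\begin{lemma}\label{l:overlap}
There is $\eta>0$ such that $\omega m^\eta\to0$ and the following hold on every ground set.
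\begin{enumerate}[\rm(i)]
\item For fixed $L$, the expected number of pairs of distinct tiles of weight at most $L$ that share an edge is $o(m)$.
\item For every $A$ there is a constant $\mu=\mu(A)$ such that, with probability $1-O(m^{-A})$, no edge lies in more than $\mu$ tiles of weight at most $m^\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (b) and (c), distinct tiles share no edge. In case (a), strict balance gives $\delta\in(0,1]$ such that
\[
m^{d-v(J)}\omega^{\kappa-e(J)}\lesssim m^{\,e(J)(d-1)/\kappa-(v(J)-1)}\le m^{-\delta}
\]
for all subgraphs $J$ of $H$ with $1\le e(J)<\kappa$. Take $\eta\le\delta/(2\kappa)$ small enough that $\omega m^\eta\to0$.

Each edge has weight at most $t$ with probability at most $\omega t$. Consider sequences of $j$ tiles in which each tile after the first shares some, but not all, of its edges with the union of the earlier ones. Choosing the tiles in order shows that the expected number of such sequences with all edge weights at most $t$ is
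\[
O_j\big(m\,t^\kappa\,(m^{-\delta}t^\kappa)^{j-1}\big),\qquad t\ge1 .
\]
The case $j=2$ gives (i). A union of fewer than $j$ tiles contains a bounded number of tiles. So if an edge lies in sufficiently many tiles of weight at most $m^\eta$, then there is such a sequence with $t=m^\eta$. This has probability $O_j(m^{2-(j-1)\delta/2})$, and (ii) follows by taking $j$ large.
\end{proof}

\subsection{Penalized problems}
For $L,\Lambda>0$ define, in the instance of size $m$,
\begin{align*}
P_L&=\min_{M}\Big\{\sum_{c\in M}w_c+L(m-|M|)\Big\},\\
F_\Lambda&=\min_{I}\Big\{\sum_{c\in I}w_c+\Lambda\cdot\#\{\text{vertices not covered by }I\}\Big\}.
\end{align*}
Here $M$ ranges over packings, and $I$ ranges over all sets of \emph{at most $m$ tiles}, which may overlap. An optimal $M$ has no tile heavier than $L$, and an optimal $I$ has no tile heavier than $d\Lambda$.

\begin{lemma}\label{l:penalty}
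We have $F_{L/d}\le P_L\le\min\{F_L,Z\}$, and for all $t>0$
\[
\P(|P_L-\E P_L|\ge t)\le2\exp\{-2t^2/(dmL^2)\}.
\]
\end{lemma}

\begin{proof}
A packing $M$ leaves $d(m-|M|)$ vertices uncovered, so $F_{L/d}\le P_L$. Clearly $P_L\le Z$. Next let $I$ consist of at most $m$ tiles and leave $u$ vertices uncovered. List its tiles in any order, and let $M$ consist of those that are disjoint from all earlier ones. Every other tile covers at most $d-1$ new vertices, so
\[
dm-u\le d|M|+(d-1)(m-|M|).
\]
Hence $m-|M|\le u$, which gives $P_L\le F_L$.

For the last claim, order the $dm$ vertices and group the edges by their last vertex. Changing the weights in the group of $v$ affects only tiles containing $v$. A packing has at most one such tile, and dropping it costs at most $L$. The bounded differences inequality \cite{McD} therefore applies with $dm$ differences equal to $L$.
\end{proof}

\subsection{Proof overview}
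In Section~\ref{s:interp} we prove that $\E F_\Lambda/m$ has a limit $\gamma(\Lambda)$, depending only on $\Lambda,d,\kappa,h$. The constant in Theorem~\ref{t:main} will be
\begin{equation}\label{e:gamma}
\gamma=\lim_{\Lambda\to\infty}\gamma(\Lambda)=\sup_\Lambda\gamma(\Lambda).
\end{equation}
Lemma~\ref{l:penalty} then gives the lower bound on $Z$. In Section~\ref{s:surplus} we show that removing a surplus of $\ep n$ from each class increases a modified optimum by a factor of at most $\exp(C\ep^\sigma)$. With $\ep=1$ this shows that $\gamma$ is finite, and with $\ep\to0$ it gives the matching upper bound. Theorem~\ref{t:cavity} is proved in Section~\ref{s:cavity}.

\section{Interpolation for covers}\label{s:interp}

Fix $\Lambda>0$. The \emph{Poisson model} of size $m$ has the same vertices as the instance of size $m$. Its tile weights form a Poisson process on $[0,d\Lambda]$ with intensity $m\kappa t^{\kappa-1}dt$. Each tile has $d$ \emph{slots}, $d/h$ for each class, and each slot is attached independently to a uniformly random vertex of its class. A tile covers the vertices to which its slots are attached. We define $F_\Lambda$ as before, and write $a_m$ for its expectation in this model. Note that $0\le a_m\le d\Lambda m$.

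\subsection{Splitting a class}
Fix one class. Suppose its slots are given colors $1,\dots,q$, with $q\le d$, before they are attached. Let $n=n_1+\dots+n_q$ with $n_i\ge n/(5d)$. To \emph{split} the class means to divide its vertices into groups of sizes $n_1,\dots,n_q$, and to attach each slot of color $i$ to a uniformly random vertex of group $i$. The other classes may already have been split.

\begin{lemma}\label{l:split}
The expectation of $F_\Lambda$ before a split exceeds its expectation after the split by at most $C\Lambda m^{2/3}$.
\end{lemma}

\begin{proof}
Put $\alpha_i=n_i/n$. In the \emph{state} $(u,\mathbf t)$, with $\mathbf t=(t_1,\dots,t_q)$, the class consists of $u$ mixed vertices and $t_i$ vertices of color $i$. Independently, each slot of color $i$ is attached to any given mixed vertex with probability $1/n$, and to any given vertex of color $i$ with probability $1/n_i$. With the remaining probability
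\[
\nu_i=1-u/n-t_i/n_i
\]
it is \emph{free}. We only consider states with all $\nu_i\ge0$. The penalty is charged for the uncovered vertices that are present, and the bound $|I|\le m$ is unchanged. Let $\Phi(u,\mathbf t)$ be the expected optimum. We must compare $\Phi(n,\mathbf 0)$ with $\Phi(0,(n_1,\dots,n_q))$.

Condition on the whole system in state $(u,\mathbf t)$, and let $F$ be its optimum. A new mixed vertex is added by letting it take each free slot of color $i$ independently with probability $1/(n\nu_i)$. A new vertex of color $i$ is added by letting it take each free slot of color $i$ with probability $1/(n_i\nu_i)$. In either case the optimum increases by an amount in $[0,\Lambda]$.

For $0\le\lambda<\Lambda$, let $B_\lambda$ be the set of free slots of this class whose tile belongs to some admissible $I$ of value at most $F+\lambda$. The increase exceeds $\lambda$ if and only if the new vertex takes no slot of $B_\lambda$. Let $b_i$ count the slots of color $i$ in $B_\lambda$, and set $x_i=b_i/(n_i\nu_i)$. We use the elementary bounds
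\begin{equation}\label{e:exp}
(1-p)^b\le e^{-pb}\le(1-p)^b+p,\qquad 0\le p\le1,\quad b=0,1,2,\dots
\end{equation}
By convexity, a new mixed vertex misses $B_\lambda$ with probability at most
\[
\exp\Big\{-\sum_i\alpha_ix_i\Big\}\le\sum_i\alpha_ie^{-x_i}
\le\sum_i\alpha_i\Big(1-\frac1{n_i\nu_i}\Big)^{b_i}+\sum_i\frac1{n\nu_i}.
\]
The first sum on the right is the probability of a miss for a new vertex of random color, chosen with probabilities $\alpha_i$. Integrating over $\lambda$ gives
\begin{equation}\label{e:step}
\Phi(u+1,\mathbf t)\le\sum_i\alpha_i\Phi(u,\mathbf t+\mathbf e_i)+\sum_i\frac{\Lambda}{n\nu_i},
\end{equation}
where $\mathbf e_i$ is the $i$-th unit vector.

Let $r=\lceil n^{2/3}\rceil$. Then $\Phi(n,\mathbf 0)\le\Phi(n-r,\mathbf 0)+\Lambda r$. Starting from $(n-r,\mathbf 0)$, replace the mixed vertices one at a time by vertices of independent random colors. After $t$ replacements,
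\[
\nu_i=r/n+(\alpha_it-t_i)/n_i .
\]
Stop as soon as $|t_i-\alpha_it|>\alpha_ir/2$ for some $i$. Until then $\nu_i\ge r/(2n)$, so the errors in \eqref{e:step} add up to $O(\Lambda n/r)$. By Kolmogorov's inequality the process is stopped with probability $O(n/r^2)=O(m^{-1/3})$, and in that case we use $\Phi\le d\Lambda m$. Otherwise it ends in a state $(0,\mathbf t)$ with $t_i\le n_i$ for all $i$, where $\Phi(0,\mathbf t)\le\Phi(0,(n_1,\dots,n_q))$. All the errors are $O(\Lambda m^{2/3})$.
\end{proof}

\subsection{The limit in the Poisson model}

\begin{ppn}\label{p:poisson}
The limit $\gamma(\Lambda)=\lim_m a_m/m$ exists. It is nondecreasing in $\Lambda$, and satisfies $\gamma(1)\ge1/e$ and $\gamma(\Lambda)/\Lambda\to0$ as $\Lambda\to\infty$. Its value for $h=1$ is at most its value for $h=d$.
\end{ppn}

\begin{proof}
Let $m=m_1+m_2$ with $m_1,m_2\ge m/5$. Give each tile, and all of its slots, color $i$ with probability $m_i/m$. Split each class in turn, with group sizes $dm_i/h$. The result is a disjoint union of Poisson models of sizes $m_1$ and $m_2$, in which at most $m$ tiles may be chosen in total. Its optimum is at most the sum of the two separate optima. By Lemma~\ref{l:split},
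\[
a_m\le a_{m_1}+a_{m_2}+C\Lambda m^{2/3}.
\]
Fix $\ell$, and write $m$ as a sum of terms that all equal $\ell$, except for one in $[\ell,2\ell)$. Repeatedly bisect this list of terms. Each half has at least a fifth of the total, and the errors sum to $O(\Lambda m\ell^{-1/3})$. Therefore $\limsup_m a_m/m\le a_\ell/\ell+C\Lambda\ell^{-1/3}$. Taking the lower limit in $\ell$ proves that the limit exists.

Monotonicity in $\Lambda$ is clear. With probability at least $1/e$, a given vertex lies in no tile of weight at most $1$. Each such vertex contributes at least $1/d$ to $F_1$, so $\gamma(1)\ge1/e$.

Next fix $\ep>0$, and choose $\lceil\ep n\rceil$ vertices in each class. For $K\le d\Lambda$, the probability that they contain no tile with $d$ distinct vertices and weight at most $K$ is $\exp\{-(1+o(1))K^\kappa\ep^dm\}$. There are at most $2^{dm}$ choices, so for a large $K=K(\ep)$, with high probability every choice contains such a tile. A maximal packing of such tiles then leaves at most $\ep dm$ vertices uncovered. Hence $\gamma(\Lambda)\le K(\ep)+\ep d\Lambda$ for large $\Lambda$.

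Finally, take $h=1$ and give the $i$-th slot of every tile color $i$. Splitting into $d$ equal groups produces the model with $h=d$, so Lemma~\ref{l:split} gives the last claim.
\end{proof}

\subsection{Comparison with the Poisson model}
We return to the original models. The next argument is a form of the Chen--Stein method \cite{AGG}.

\begin{lemma}\label{l:compare}
In the instance of size $m$, we have $\E F_\Lambda/m\to\gamma(\Lambda)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\Lambda$. Call a tile \emph{light} if its weight is at most $d\Lambda$. Then $F=F_\Lambda$ is a function of the point process $\mathcal X$ that records the vertex set and weight of each light tile. Let $\nabla_{c,w}F$ be the change in $F$ on adding the point $(V(c),w)$. It is bounded by $d\Lambda$ in absolute value, and vanishes if $w>d\Lambda$.

Let $\mathcal Y$ be an independent Poisson process with the same mean measure as $\mathcal X$. By \eqref{e:density}, this measure differs by $o(m)$ in total variation from the mean measure of the Poisson model. Thus $\E F(\mathcal Y)=a_m+o(m)$.

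For $s\in[0,1]$, form $\mathcal X_s$ by keeping each point of $\mathcal X$ with probability $s$ and each point of $\mathcal Y$ with probability $1-s$, independently. Then
\[
\frac{d}{ds}\E F(\mathcal X_s)=\sum_c\E\big[\nabla_{c,w_c}F(\mathcal X_s-c)-\nabla_{c,w'}F(\mathcal X_s)\big].
\]
Here $w'$ is an independent copy of $w_c$, and $\mathcal X_s-c$ omits the point of $\mathcal X$ that comes from $c$, if there is one.

Let $\mathcal X_s^c$ be obtained from $\mathcal X_s$ by deleting every point of $\mathcal X$ whose tile shares an edge with $c$, including $c$ itself. It is independent of $w_c$. So the two terms have equal expectations if both are evaluated at $\mathcal X_s^c$.

This replacement changes the first term only if $c$ and another tile sharing an edge with it are both light. By Lemma~\ref{l:overlap}(i), the total error is $o(m)$. It changes the second term only if $w'\le d\Lambda$ and one of the $O(m^{d-2})$ deleted tiles is light. A tile is light with probability $O(m^{1-d})$, so this total error is $O(m^d\cdot m^{1-d}\cdot m^{d-2}\cdot m^{1-d})=O(1)$. Integrating over $s$ gives $\E F(\mathcal X)=\E F(\mathcal Y)+o(m)$.
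\end{proof}

\section{Removal of surplus vertices}\label{s:surplus}

\subsection{Modified weights}
We first make heavy tiles more expensive, and cap their cost. This ensures that all relevant tiles lie in the range covered by Lemma~\ref{l:overlap}(ii). Let $T=m^{2d+1}$, and fix $p\ge1$ with $(2d+1)/p<\eta$. For a parameter $L\ge1$, define
\[
\psi(w)=\max\{w,\,w^p/L^{p-1}\},\qquad \phi(w)=\min\{\psi(w),T\}.
\]
We call $\phi(w_c)$ the \emph{cost} of $c$. For fixed $L$ and large $m$, we have $\phi(w)=w$ for $w\le L$, and
\begin{equation}\label{e:psi}
\psi^{-1}(T)\le m^\eta\le1/\omega,\qquad
\psi(\lambda w)\ge\lambda^p\psi(w)\quad\text{for }0\le\lambda\le1 .
\end{equation}
For a set $U$ of vertices, let $G(U)$ be the minimum cost of a packing of $m$ tiles in $U$. Let $G_-(U)$ be the same with $m-1$ tiles. Among optimal packings we always choose one uniformly at random. Write $U_0$ for the instance of size $m$, and put $\sigma=\kappa/(p+\kappa)$.

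\begin{ppn}\label{p:surplus}
There is a constant $C$, not depending on $L$, such that the following holds for each fixed $L\ge1$ and all large $m$. If $0<\ep\le1$ and every class of the ground set $U$ has surplus at most $\ep n$, then
\[
\E G(U_0)+1\le\exp(C\ep^\sigma)\,\big(\E G(U)+1\big).
\]
\end{ppn}

\subsection{Removing one vertex}

\begin{lemma}\label{l:one}
Let $U$ be a ground set, let $y$ be a vertex in a class of surplus $k\ge1$, and let $U'=U\setminus\{y\}$. For fixed $L$ and all large $m$,
\[
\E G(U')-\E G(U)\le C\,n^{-\sigma}k^{\sigma-1}\big(\E G(U')+1\big),
\]
where $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
Let $R=(n/k)^{1-\sigma}\ge1$.

\emph{Step 1: the gain from $y$.} Let $\phi_y$ be the cost of the tile covering $y$ in the optimal packing of $U$, with $\phi_y=0$ if $y$ is uncovered. By symmetry within the class of $y$,
\begin{equation}\label{e:phi.y}
\E\phi_y=\frac{d/h}{n+k}\,\E G(U)\le\frac{\E G(U')}{m}.
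\end{equation}
For each tile $c$ of $U$ containing $y$, put
\[
g_c=G(U')-G_-(U\setminus V(c)).
\]
If $y$ is uncovered then $G(U')=G(U)$. If it is covered by $c$, then $G(U')-G(U)=g_c-\phi(w_c)\le g_c$. Distinguishing whether or not $g_c\le R\phi(w_c)$, we obtain in all cases
\begin{equation}\label{e:gain}
G(U')-G(U)\le R\phi_y+\sum_{c\ni y}g_c\,\Ind{\phi(w_c)<g_c/R}.
\end{equation}

\emph{Step 2: exchanging $y$ for an uncovered vertex.} For a tile $b$ of $U'$, let $G^b(U')$ be the value of $G(U')$ after the weights of all edges of $b$ are set to infinity. Tiles using those edges then cost $T$. Define the \emph{threshold}
\[
\theta_b=G^b(U')-G_-(U'\setminus V(b)).
\]
It does not depend on the weights of the edges of $b$. Also $\theta_b\le T$, since $b$ remains available at cost $T$.

Let $c\ni y$, and let $x\in U\setminus V(c)$ lie in the class of $y$. Let $c^x$ be the tile of $U'$ obtained from $c$ by replacing $y$ with $x$. An optimal packing for $G_-(U\setminus V(c))$ leaves exactly $k$ vertices of this class uncovered. If $x$ is one of them, then
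\[
G_-(U'\setminus V(c^x))=G_-(U\setminus V(c)).
\]
Since $G^{c^x}(U')\ge G(U')$, it follows that $\theta_{c^x}\ge g_c$ for at least $k$ choices of $x$. The function $t\mapsto t\,\Ind{\phi(w_c)<t/R}$ is nonnegative and nondecreasing. The sum in \eqref{e:gain} is therefore at most
\[
\frac1k\sum_{c\ni y}\sum_x\theta_{c^x}\,\Ind{\phi(w_c)<\theta_{c^x}/R},
\]
where $x$ now ranges over \emph{all} vertices of the class outside $V(c)$.

Every edge of $c$ either contains $y$, and so lies outside $U'$, or is an edge of $c^x$. Thus $w_c$ is independent of $\theta_{c^x}$. Moreover each tile $b$ of $U'$ equals $c^x$ for at most $d$ pairs $(c,x)$. Writing $Q(t)=\P(\phi(w_c)<t)$, which vanishes for $t\le0$, we get
\begin{equation}\label{e:swap}
\E\sum_{c\ni y}g_c\,\Ind{\phi(w_c)<g_c/R}\le\frac dk\sum_{b}\E\big[\theta_b\,Q(\theta_b/R)\big].
\end{equation}

\emph{Step 3: high thresholds are paid for by the optimum.} When $\theta_b>0$, let $s_b=\psi^{-1}(\theta_b)$. Let $E_b$ be the event that $\theta_b>0$ and that all $\kappa$ edges of $b$ have weights in $[s_b/(2\kappa),s_b/\kappa)$. By \eqref{e:psi} we have $\omega s_b\le1$ and $\psi^{-1}(\theta_b/R)\le R^{-1/p}s_b$. Since $\theta_b$ is independent of the edges of $b$, on the event $\theta_b>0$ this gives
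\begin{equation}\label{e:window}
Q(\theta_b/R)\le(\omega R^{-1/p}s_b)^\kappa\lesssim R^{-\kappa/p}\,\P(E_b\mid\theta_b).
\end{equation}

On $E_b$ we have $w_b<s_b$, so $\phi(w_b)<\theta_b$ and
\[
G(U')\le\phi(w_b)+G_-(U'\setminus V(b))<G^b(U').
\]
Hence the optimal packing of $U'$ contains a tile $b'$ that shares an edge with $b$; possibly $b'=b$. This tile has weight at least $s_b/(2\kappa)$. By \eqref{e:psi} and $\theta_b\le T$, its cost is at least $(2\kappa)^{-p}\theta_b$. Charge $b$ to one such tile $b'$.

Every charged tile $b$ has weight at most $m^\eta$. Apply Lemma~\ref{l:overlap}(ii) with $A=3d+2$. On the event described there, each $b'$ receives at most $\kappa\mu$ charges, so
\[
\sum_b\theta_b\mathbf 1_{E_b}\le(2\kappa)^p\kappa\mu\,G(U').
\]
On the complement the sum is $O(m^dT)$, which contributes $o(1)$ to the expectation. With \eqref{e:window}, we conclude that
\begin{equation}\label{e:charge}
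\sum_b\E\big[\theta_b\,Q(\theta_b/R)\big]\lesssim R^{-\kappa/p}\big(\E G(U')+1\big).
\end{equation}

Combining \eqref{e:phi.y}, \eqref{e:gain}, \eqref{e:swap} and \eqref{e:charge} gives
\[
\E G(U')-\E G(U)\lesssim\Big(\frac Rn+\frac{R^{-\kappa/p}}k\Big)\big(\E G(U')+1\big).
\]
Since $R^{1+\kappa/p}=n/k$, both terms in the first bracket equal $n^{-\sigma}k^{\sigma-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:surplus}]
For large $m$, the factor $Cn^{-\sigma}k^{\sigma-1}$ in Lemma~\ref{l:one} is at most $1/2$. Removing a vertex from a class of surplus $k$ therefore increases $\log(\E G+1)$ by at most $2Cn^{-\sigma}k^{\sigma-1}$. Remove the surplus vertices one class at a time. Each of the $h$ classes contributes at most
\[
2Cn^{-\sigma}\sum_{1\le k\le\ep n}k^{\sigma-1}\le2C\ep^\sigma/\sigma.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
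Define $\gamma$ by \eqref{e:gamma}. It is positive by Proposition~\ref{p:poisson}. By Lemmas~\ref{l:penalty} and~\ref{l:compare}, for every $L$,
\begin{equation}\label{e:sandwich}
\gamma(L/d)\le\liminf_m\frac{\E P_L}m\le\limsup_m\frac{\E P_L}m\le\gamma(L).
\end{equation}
Since $P_L\le Z$, this gives $\liminf\E Z/m\ge\gamma$.

For the upper bound fix $\ep\in(0,1]$. By Proposition~\ref{p:poisson} we can choose $L\ge1$ with $\gamma(L)+\ep\le\ep L/3$. Let $U$ be the instance of size $m'=\lfloor(1+\ep)m\rfloor$. By \eqref{e:sandwich} and Lemma~\ref{l:penalty}, outside an event of exponentially small probability this instance satisfies
\[
P_L\le(\gamma(L)+\ep)m'.
\]
The packing attaining $P_L$ then has at least $m'-\ep m'/3\ge m$ tiles. Each has weight at most $L$, and their total weight is at most $(\gamma(L)+\ep)m'$. These bounds refer to the scale $\omega_{m'}$. They remain true in the scale $\omega_m$, because $\omega_m\ge\omega_{m'}$. Since $\phi(w)=w$ on $[0,L]$ and always $G(U)\le mT$, we get
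\[
\E G(U)\le(\gamma(L)+\ep)m'+o(1).
\]
Proposition~\ref{p:surplus} now yields
\begin{equation}\label{e:upper}
\limsup_m\frac{\E G(U_0)}m\le\exp(C\ep^\sigma)(1+\ep)(\gamma(L)+\ep).
\end{equation}

If $G(U_0)<T$, then no tile of the optimal packing has capped cost, and so $Z\le G(U_0)$. Comparison with a fixed packing gives $\|Z\|_2\lesssim m/\omega\lesssim m^d$. By the Cauchy--Schwarz and Markov inequalities,
\[
\E\big[Z;\,G(U_0)\ge T\big]\lesssim m^d\big(\E G(U_0)/T\big)^{1/2}=\big(\E G(U_0)/m\big)^{1/2},
\]
which is bounded. Thus \eqref{e:upper} also bounds $\limsup\E Z/m$. Taking $\ep=1$ shows that $\gamma$ is finite. Using $\gamma(L)\le\gamma$ and letting $\ep\to0$ then shows that $\E Z/m\to\gamma$.

Finally, because $P_L\le Z$,
\[
\E\Big|\frac Zm-\gamma\Big|\le\frac{\E Z-\E P_L}m+\frac{\E|P_L-\E P_L|}m+\Big|\frac{\E P_L}m-\gamma\Big|.
\]
By Lemma~\ref{l:penalty} and \eqref{e:sandwich}, the upper limit of the right side is at most $2(\gamma-\gamma(L/d))$. This tends to zero as $L\to\infty$, so $Z/m\to\gamma$ in $L^1$.

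Write $\gamma_{d,\kappa}$ for $\gamma$ when $h=1$, and $\gamma_d^\times$ when $h=d$ and $\kappa=1$. Undoing the scaling by $\omega$ gives (a), (b) and (c). The inequality $\gamma_{d,1}\le\gamma_d^\times$ follows from Proposition~\ref{p:poisson}.
\end{proof}

\section{The cavity bound}\label{s:cavity}

In this section we prove Theorem~\ref{t:cavity}. We apply the interpolation of \cite{FLe,PT} to the covering problem in the Poisson model with $h=1$, so that $n=dm$. The constraint on the number of tiles is replaced by a fugacity, which is sent to zero at the end.

\subsection{Partition function}
Fix $\Lambda>0$ and $z\in(0,1]$, and put $b=1-e^{-\beta\Lambda}$. Constants in this section may depend on all of these parameters. Let
\[
Y=\sum_I\ \prod_{c\in I}z^de^{-\beta w_c}\ \prod_v\big(1-b\,\Ind{I\text{ does not cover }v}\big),
\]
where the sum is over all sets of tiles. The set attaining $F_\Lambda$ shows that
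\begin{equation}\label{e:Y.lower}
\log Y\ge dm\log z-\beta F_\Lambda .
\end{equation}
Let $X=e^{-zS}$. For integers $j\ge1$, the Laplace functional of the Poisson process gives
\[
\E X^j=e^{-p_j},\qquad p_j=\int(1-e^{-jzr})\,\pi(dr).
\]

In the state $(u,s)$ there are $u$ vertices. Independently, each slot is attached to any given vertex with probability $1/n$, is \emph{tilted} with probability $s$, and is free with probability $\nu=1-s-u/n$. A tilted slot carries an independent copy of $X$, and multiplies the term of $I$ by $1/(1-bX)$ whenever its tile is in $I$. Let $\Phi(u,s)=\E\log Y$ in this state. Then $\Phi$ is nonincreasing in $u$, and $0\le\partial_s\Phi\le Cn$. The state $(n,0)$ is the Poisson model. In the state $(0,1)$ the tiles do not interact, so
\begin{equation}\label{e:free}
\Phi(0,1)=m\int_0^{d\Lambda}\E\log\Big(1+e^{-\beta t}\prod_{i=1}^d\frac z{1-bX_i}\Big)\kappa t^{\kappa-1}\,dt,
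\end{equation}
where the $X_i$ are independent copies of $X$.

\subsection{Replacing vertices by tilts}

\begin{lemma}\label{l:tilt}
We have $\Phi(n,0)\le\Phi(0,1)+nK+O(\sqrt n)$, where
\[
K=\E\log(1-bX)-\int\E\log\frac{1-bXe^{-zr}}{1-bX}\,\pi(dr).
\]
\end{lemma}

\begin{proof}
Expanding the logarithms gives
\[
K=-\sum_{j\ge1}\frac{b^j}j\,e^{-p_j}(1+p_j).
\]
Let $\langle\cdot\rangle$ denote the average over independent samples $I_1,I_2,\dots$, each drawn with probability proportional to its term in $Y$. Let $n\nu q_j$ be the number of free slots whose tile lies in $I_1\cup\dots\cup I_j$.

Tilting a free slot of the tile $c$ increases $\log Y$ by
\[
\log\frac{1-bX\langle\Ind{c\notin I_1}\rangle}{1-bX}
=\sum_{j\ge1}\frac{b^jX^j}j\big\langle\Ind{c\in I_1\cup\dots\cup I_j}\big\rangle .
\]
Summing over the free slots and dividing by $\nu$, we find
\[
\partial_s\Phi(u,s)=n\sum_{j\ge1}\frac{b^j}j\,e^{-p_j}\,\E\langle q_j\rangle .
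\]
A new vertex takes each free slot with probability $1/(n\nu)$. By \eqref{e:exp},
\[
\Phi(u+1,s)-\Phi(u,s)
=-\sum_{j\ge1}\frac{b^j}j\,\E\Big\langle\Big(1-\frac1{n\nu}\Big)^{n\nu q_j}\Big\rangle
\le-\sum_{j\ge1}\frac{b^j}j\,\E\langle e^{-q_j}\rangle+\frac{\beta\Lambda}{n\nu}.
\]
The tangent bound $e^{-q}\ge e^{-p}(1+p-q)$ now gives
\begin{equation}\label{e:tangent}
\Phi(u+1,s)\le\Phi(u,s)+\frac1n\,\partial_s\Phi(u,s)+K+\frac{\beta\Lambda}{n\nu}.
\end{equation}

To sum this inequality we average over $s$. Let $\ep=\lceil\sqrt n\rceil/n$ and $u_0=n(1-2\ep)$. For $0\le u\le u_0$ define
\[
W_u=[1-u/n-2\ep,\ 1-u/n-\ep],\qquad \Psi(u)=\frac1\ep\int_{W_u}\Phi(u,s)\,ds .
\]
The interval $W_u$ is $W_{u+1}$ shifted by $1/n$, and $\Phi(u,\cdot)$ varies by $O(1)$ over intervals of length $1/n$. Comparing the contributions of the two ends, we get
\[
\int_{W_{u+1}}\Big(\Phi(u,s)+\frac1n\,\partial_s\Phi(u,s)\Big)ds=\int_{W_u}\Phi(u,s)\,ds+O(1/n).
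\]
Averaging \eqref{e:tangent} over $s\in W_{u+1}$ therefore yields
\[
\Psi(u+1)\le\Psi(u)+K+O\big(1/(n\ep)\big).
\]
By monotonicity, $\Phi(n,0)\le\Psi(u_0)$ and $\Psi(0)\le\Phi(0,1)$. Summing over $u<u_0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cavity}]
Combine \eqref{e:Y.lower}, \eqref{e:free} and Lemma~\ref{l:tilt}, divide by $m$, and let $m\to\infty$. Since $1-bX_i\ge1-X_i$, we obtain
\begin{align*}
-\beta\gamma(\Lambda)\le{}&\int_0^\infty\E\log\Big(1+e^{-\beta t}\prod_{i=1}^d\frac z{1-X_i}\Big)\kappa t^{\kappa-1}\,dt\\
&+d\,\E\log\frac{1-bX}z-d\int\E\log\frac{1-bXe^{-zr}}{1-bX}\,\pi(dr).
\end{align*}
Let $\Lambda\to\infty$, so that $b\to1$, and then let $z\to0$.

In the first term, $z/(1-X_i)$ tends to $1/S_i$ and is bounded by $1+1/S_i$. For $x\ge1$ the integral of $\log(1+xe^{-\beta t})\,\kappa t^{\kappa-1}$ is $O(1+(\log x)^{\kappa+1})$. So the moment assumption on $S$ allows dominated convergence.

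As $b\to1$, the second term converges monotonically to $d\,\E\log((1-X)/z)$, which is at most $d\,\E\log S$. In the last term the integrand is nonnegative and tends to $\log(1+r/S)$, so Fatou's lemma applies. The resulting inequality is \eqref{e:cavity}.
\end{proof}

\end{document}
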